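# Reliable Computation in One Dimension under Insertions and Deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether a line of identical finite-state cells can compute reliably when noise deletes cells and inserts new ones. For noise that only changes states, Gács proved in 1986 that a constant noise rate can be tolerated. His construction needs a fixed lattice, and to our knowledge no threshold theorem was known once the lattice itself is corrupted.

We give a nearest-neighbor rule, whose cells may divide and die, that simulates a given cellular automaton on $n$ cells for $T$ steps with $\mathrm{polylog}(nT)$ overhead in space and time. In every step, each cell may be replaced, with a fixed positive probability, by a short word of an adversary's choice. The rule does not depend on $n$, $T$, position or time.

## 1 Introduction

A *rule* over a finite alphabet $S$ is a map $F$ that takes the states of a cell and its two neighbors to a word of length at most two. A neighbor beyond the end of the word is read as $\#$. One step replaces all cells of a finite word by their images simultaneously, so a cell may change its state, divide or die. These are Lindenmayer systems with interactions [Lin68]. Cellular automata are the rules whose images all have length one.

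Under *$\varepsilon$-noise*, each cell is independently *faulty* with probability $\varepsilon$ in each step. An adversary who sees the past and the current set of faulty cells replaces each faulty cell by any word of length at most four. This includes applying $F$ and then passing the result through a channel that deletes, substitutes or appends a letter to each letter with probability $\varepsilon/2$. Both division and death are needed here. Without death, insertions make the word grow exponentially. Without division, deletions erase a word of length $n$ in $O(\log n)$ steps.

Reliable computation from unreliable parts goes back to von Neumann [vN56], whose circuits have fault-free wiring. Gács and Reif [GR88] gave a reliable cellular automaton in three dimensions. In one dimension, Tsirelson [Tsi78] stored a bit using a rule that varies in space and time. Gács [Gác86, Gác01], building on ideas of Kurdyumov [Kur78], achieved reliable computation with a single rule, and Çapuni and Gács [ÇG21] did so for Turing machines. In all of these results a fault changes the contents of a site, while the sites stay in place. Codes for insertions and deletions [SZ99, HS17] do cope with lost positions, but they assume a fault-free decoder.

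Thus it has remained open whether a local, noisy mechanism can correct insertions and deletions at a constant rate and compute while doing so. Theorem 1 shows that it can.

### 1.1 Our result

Let $G$ be a nearest-neighbor cellular automaton over an alphabet $\Gamma$, acting on finite words with blanks outside.

**Theorem 1.** *For every $G$ there are a rule $F$ and constants $\varepsilon,c>0$ with the following property. Let $n,T\ge1$, $0<\delta<1/2$ and $L=\log_2(2nT/\delta)$. There are an integer $\Delta\le L^c$ and maps $\mathsf{Enc}$ and $\mathsf{Dec}$ such that, for every $x\in\Gamma^n$ and every adversary, the run of $F$ from $\mathsf{Enc}(x)$ under $\varepsilon$-noise satisfies the following with probability at least $1-\delta$.*

1. *For every $i\le T$, $\mathsf{Dec}$ maps the word at time $i\Delta$ to $G^i(x)$.*
2. *Up to time $T\Delta$ the word never has more than $nL^c$ cells.*

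*On words of this length both maps take time $nL^{O(1)}$, and the decoder is not told $i$.*

Taking $G$ to be the identity gives a self-correcting memory. For any fixed $\gamma>0$, $N$ cells hold $N^{1-\gamma}$ bits for $\exp(N^{\Omega(1)})$ steps.

Theorem 1 is incomparable with Gács's theorem. It tolerates more general faults, but it uses division and death. Our proof is self-contained apart from Kleene's recursion theorem.

### 1.2 Our approach

We use the architecture of Gács [Gác86, Gác01]. Cells carry an address and an age, a block of $Q$ cells simulates one cell of the same rule, and a payload track runs $G$. The self-reference is arranged as in [DRS12]. The analysis reduces the noise level by level, as in [Gác01, AGP06].

The repair mechanism is different. Cells that are not part of a nearly complete block are made to die, and a block that has lost cells stretches back to full length. Each decision is voted on in many rounds, of which a few faults can spoil only a few. We never align one block with another. A spurious block, even one whose clock is wrong, is an inserted cell at the next level and is removed there.

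Death creates a difficulty that a fixed lattice does not have. When a long stretch of cells dies at once, the debris of faults that were far apart is brought together. Faults at higher levels are therefore neither independent nor local. We control them by a weighted inequality in which a dying stretch counts as having no length. Our main technical result, Theorem 9, says that this inequality passes from one level to the next while the noise parameter is squared.

### 1.3 Processes of variable length

Toom [Too04] found a non-ergodic one-dimensional process in which components disappear. Ramos and Toom [RT10] gave numerical evidence that non-ergodicity is compatible with growth. These processes retain at most a bias between two states, and they do not compute.

Goldwasser, Ostrovsky, Scafuro and Sealfon [GOSS18] maintain the size of a population of dividing and dying agents against insertions and deletions. Their agents meet in random pairs, and they ask what can be done with local communication. Their protocol, like ours, kills agents whose clocks disagree. Their adversary chooses where to strike but affects a vanishing fraction of the agents.

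### 1.4 Organization

Section 2 defines the class of noisy histories that is preserved from level to level. Section 3 gives the rule, and Section 4 shows that it recovers from a bounded number of faults. Section 5 passes from one level to the next. Section 6 proves Theorem 1, and Section 7 lists some open questions.

## 2 Preliminaries

Our rule has *live* states and $Q$ *dead* states $\dagger_0,\dots,\dagger_{Q-1}$. A live cell has one or two children. Whatever its neighbors, $\dagger_j$ becomes $\dagger_{j-1}$ for $j>0$, and $\dagger_0$ has no child. The rule also accepts $\bot$ ("no information") in place of a neighbor, and it treats a dead neighbor as $\bot$.

Simulated cells may be out of step with each other, so we need a slightly more general notion of a run.

**Definition 1.** A *history* is a sequence $V_0,V_1,\dots$ of finite linearly ordered sets of cells, with order-preserving parent maps $V_{s+1}\to V_s$. The first and last cells of each generation are *markers*, each a child of the corresponding earlier marker. Every other cell has a state in $S$ and a label called its *phase*.

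**Definition 2.** Let $v$ be live, and let $u$ be the nearest cell on its right that is live or a marker. The *true* right reading of $v$ is $\#$ if $u$ is a marker, the state of $u$ if $u$ has the phase of $v$, and $\bot$ otherwise.

The true reading is always *permitted*. The reading $\bot$ is also permitted, unless $u$ is adjacent to $v$ and no cell lies strictly between their parents. At time $0$ the condition on parents is omitted. Left readings are defined symmetrically.

A cell in state $\sigma$ is *normal* if its children have its phase and spell $F(p,\sigma,q)$, where $p,q$ are permitted readings if the cell is live. A marker is normal if it has one child. The *cost* $c(v)$ is $0$ if $v$ is normal, and otherwise is one plus the number of children of $v$.

**Definition 3.** Write $u\to v$ in either of two cases:

- $u$ and $v$ are in the same generation, and all cells strictly between them are childless;
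- $v$ is a child of $u$, or is the first cell to the left or right of the (possibly empty) interval of children of $u$.

Let $\rho=1/30$. A *weight* is a finitely supported function $\omega\ge0$ on cells with $\omega(u)\ge\rho\,\omega(v)$ whenever $u\to v$. We write $\langle\omega,f\rangle=\sum_v\omega(v)f(v)$ and $\|\omega\|=\sum_v\omega(v)$.

The next definition uses a constant $0<\eta\le1/16$ that is fixed in Section 5.

**Definition 4.** A random history adapted to a filtration $(\mathcal F_s)$ is *$\lambda$-noisy* if there are $\mathcal F_{s+1}$-measurable numbers $X(v)\ge0$, for $v\in V_s$, with two properties. For every $\mathcal F_s$-measurable set $Z\subseteq V_s$,
$$\mathbb E\big[\lambda^{\sum_{v\in Z}X(v)}\mid\mathcal F_s\big]\le2^{|Z|}.\tag{1}$$
In every outcome and for every weight $\omega$,
$$\langle\omega,c\rangle\le\langle\omega,X\rangle+\eta\|\omega\|.\tag{2}$$

**Lemma 2.** *If $\varepsilon\le\lambda^{-5}$, a run under $\varepsilon$-noise, with markers added and a single phase, is $\lambda$-noisy.*

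*Proof.* Put $X=5$ on faulty cells and $X=0$ elsewhere. Then $c\le X$, and each cell contributes a factor of at most $1+\varepsilon\lambda^5\le2$ to (1). ∎

The term $\eta\|\omega\|$ matters only where many cells vanish together. Call a cell *crowded* if it and both adjacent cells are childless, and let $D$ be the set of crowded cells.

**Lemma 3.** *Let $M$ be the set of abnormal cells and let $\omega$ be a weight. The least weight $\omega_0$ that agrees with $\omega$ on $M$ satisfies $\|\omega_0\|\le2\sum_{v\in M\cup D}\omega_0(v)$. Consequently (2) implies*
$$\langle\omega,c\rangle\le2\langle\omega,X\rangle+4\eta\langle\omega,1_D\rangle.\tag{3}$$

*Proof.* We have $\omega_0(u)=\max_{z\in M}\rho^{\mathrm{dist}(u,z)}\omega(z)\le\omega(u)$, where distance is along arrows. If $u\notin M$ and $\omega_0(u)>0$, then $\omega_0(u)=\rho\,\omega_0(v)$ for some $v\ne u$ with $u\to v$.

A maximal run of childless cells has at most two uncrowded members. So each $v$ has at most $6$ other uncrowded predecessors in its own generation and at most $7$ in the previous one. The cells outside $M\cup D$ therefore carry at most $13\rho\|\omega_0\|\le\|\omega_0\|/2$.

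Now apply (2) to $\omega_0$ and use $c\ge1$ on $M$. This gives
$$\langle\omega,c\rangle\le\langle\omega,X\rangle+2\eta\langle\omega,c\rangle+2\eta\langle\omega,1_D\rangle,$$
and (3) follows. ∎

## 3 The rule

We choose a large absolute constant $t$, then $R$ large in terms of $t$, and then an even $Q$ large in terms of $R$ and $G$. Put
$$w=\lfloor\sqrt Q\rfloor,\qquad P=3Q,\qquad U=6RP+2,\qquad\theta=Q/(10w).$$
The word *few* means "bounded by a function of $t$ alone", and constants in $O(R)$ may depend on $t$.

### 3.1 States and messages

A live state has the following fields:

- an *age* in $[0,U)$, an *address* $a\in[0,Q)$ and a *slot* in $[0,w)$;
- a *ballot* $(j,\beta)\in[0,w)\times\{0,1\}$, which asserts that bit $j$ of the simulated state is $\beta$;
- a viability bit $\nu$ and input registers $x_L,x_0,x_R\in\{0,1,\#,\bot\}$;
- output registers $\kappa\in\{0,1,2\}$ and $y_1,y_2\in\{0,1\}$, and rank registers $r_L,r_R$;
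- two mail tracks, a constant number of counters bounded by $2P$, and a work symbol;
- a *payload* in $\Gamma\cup\{\text{blank}\}$.

States have codes of $O(\log Q)$ bits, which we pad to length $w$.

A live cell that reads $\#$ on both sides is *frozen*: it keeps its state. Otherwise it behaves as follows. Its age advances modulo $U$. Its live children receive the payload given by $G$, where blanks stay blank and readings that are not live states count as blank. The payload affects no other field.

A *cycle* of $U$ steps consists of six *stages*, followed by a *stretch* step and a *split* step. A stage has $R$ *rounds*, each with steps $0,\dots,P-1$.

A cell *hears* a reading that is a live state of its own age. It is *linked* to the left if it hears a smaller address there, and to the right if it hears a larger address there.

At step $2$ of each round, a cell clears its counters and posts a *letter* on each mail track. The letter contains the cell's slot, ballot and registers, and is labelled *local*. The cell counts its own letter as received once.

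In steps $3,\dots,P-2$, the cell takes the right-moving letter from its left neighbor and the left-moving letter from its right neighbor, provided it hears them. It removes the label "local" if it is not linked to the neighbor in question. A letter received at step $2+d$ has *delay* $d$. A reading $\#$ supplies a nonlocal letter $\#$ at each delay $1,\dots,Q$.

Step $P-1$ is the *closing step*. The cell updates its registers as described below. It then becomes $\dagger_0$ unless it is linked on both sides or received exactly $Q$ local letters in the round. We call this *erosion*.

### 3.2 The cycle

A register *adopts* from a set of votes, with threshold $z$, by taking the most frequent value if that value has more than $z$ votes. Ties are broken in a fixed order. If no value passes the threshold, the register is unchanged.

1. **Listen.** Set $\nu=1$ if at least $0.9Q$ local letters arrived in the round. Consider the ballots whose index is the cell's slot. The register $x_0$ adopts from those in local letters. The register $x_L$ adopts from those, and from the letters $\#$, that came from the left with delay in $(a+0.1Q,\,a+0.9Q)$. The register $x_R$ is symmetric, with $Q-1-a$ in place of $a$. The threshold is $\theta$.
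2. **Agree on inputs.** The bit $\nu$ adopts from its values in all local letters, with threshold $Q/5$. Each input register adopts from its values in the local letters of the same slot, with threshold $\theta$.
3. **Compute.** The first round computes $\kappa,y_1,y_2$ as described below. At the last closing step of the stage, a cell with $\nu=0$ becomes $\dagger_0$.
4. **Agree on outputs.** As in stage 2, with $\kappa$ in the role of $\nu$ and $y_1,y_2$ in the role of the input registers.
5. **Measure.** Replace $r_L$ by the maximum of $r_L$ and the number of local letters received from the left in the round. Treat $r_R$ symmetrically.
6. **Wait.** No register changes.

**Stretch.** Let $\ell$ be $r_L+r_R+1$ clipped to $[Q/2,Q]$, and let $r=\min(r_L,\ell-1)$. The cell is replaced by one or two copies, whose addresses are the integers in $[rQ/\ell,(r+1)Q/\ell)$. They keep the old slot.

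**Split.** If $\kappa=0$, the cell becomes $\dagger_a$. If $\kappa=1$, it has one child with address $a$ and ballot $(\text{slot},y_1)$. If $\kappa=2$, it has two children with addresses $2a$ and $2a+1$ modulo $Q$. Their ballot is $(\text{slot},y_1)$ if $a<Q/2$ and $(\text{slot},y_2)$ otherwise.

A live child has age $0$, and its slot is its address modulo $w$. Its input registers are $\bot$, and its other registers, tracks, counters and work symbol are cleared.

**The computation.** A *worker* consists of $w$ consecutive cells with consecutive addresses and the same value of $\lfloor a/w\rfloor$. At step $2$ of the first round of stage 3, each worker writes its three input strings, the number $Q$ and a program $\pi$ on its work symbols. It then runs a fixed universal Turing machine.

The machine interprets $x_L$ and $x_R$ as a state or as $\#$ if they spell one, and as $\bot$ otherwise. It runs $\pi$ to evaluate $F$. It then sweeps the worker, writing the number of children into $\kappa$ and the bits of their states into $y_1,y_2$. If $x_0$ does not spell a state, it writes $\kappa=0$.

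Given the text of $\pi$, the rule just described is computable in time $\mathrm{polylog}\,Q$. We use Kleene's recursion theorem in the time-bounded form of [DRS12]: a program may use its own text as a constant, at polynomial cost in time. So we can take $\pi$ to be a program for this very rule. For large $Q$ the machine needs at most $w$ cells and $O(w)<P-5$ steps.

### 3.3 The encoding

For a state $\sigma$, let $E(\sigma)$ consist of $Q$ cells as they appear after a split, with addresses $a=0,\dots,Q-1$, ballots $(a\bmod w,\sigma_{a\bmod w})$ and blank payload. Extend $E$ to words by concatenation. Call a word *static* if, in its noise-free run, every cell is live and has exactly one child at all times.

**Lemma 4.** *If $y$ is static, so is $E(y)$. A word consisting of one live cell is static.*

*Proof.* In the run from $E(y)$ every cell receives exactly $Q$ local letters in each round, so nothing is eroded. The ballots of a block and of its neighbors are read correctly. Each complete worker evaluates $F$, and stage 4 passes the result to the remaining cells. We get $\kappa=1$, $r_L=a$ and $\ell=Q$. After $U$ steps the word is therefore $E(y')$, where $y'$ is the successor of $y$. A single live cell is frozen. ∎

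## 4 Recovery from few faults

Fix a history that starts from $E(y)$, in a single phase, for some word $y$ of live states. Distances within a generation are counted in live cells. The *class* of a live cell at time $s$ consists of its phase and of $(\text{age}-s)\bmod U$. The *span* of a set of cells is the interval from its first cell to its last. Within a cycle we identify a cell with its only child.

Three facts hold under normal steps. A cell has at most four descendants after $U$ steps. A dead cell disappears within $Q$ steps. A letter is never duplicated and cannot pass a live lineage without being carried by it.

**Definition 5.** The *marks* are the abnormal steps, the children of abnormal cells, and the children of a normal division that occurs within $U$ steps after an abnormal step on the same lineage. Each mark is *blamed* on the most recent abnormal cell of its lineage. At most $7c(u)$ marks are blamed on $u$.

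**Definition 6.** Let $H$ be a large absolute constant, and let $v$ be live at time $s$. Take the live cells at distance $HQ$ on either side of $v$, or the marker if it comes first. The *window* $W(v)$ consists of the cells strictly between the ancestors of these two cells, at times in $[s-5U,s]$. Its marks are those whose step or birth takes place within this time interval. Its *inner part* is defined in the same way with $HQ/2$.

**Definition 7.** A *block* is a set of $Q-O(R)$ live cells of one class, with increasing addresses, whose span contains only few other live cells. It *stores* $\sigma$ if every member's ballot $(j,\beta)$ has $\beta=\sigma_j$, and each index $j$ occurs at least $Q/(5w)$ times among any $Q/2$ consecutive members.

**Theorem 5.** *Suppose $W(v)$ has at most $t$ marks. Then one of two cases holds. In the* degenerate case, *$W(v)$ is the whole word, and all live cells during $[s-2U,s]$ descend from a single cell of $W(v)$ or from marks. Otherwise the following hold in the inner part during $[s-2U,s]$, as far as each cycle has progressed.*

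*(a) All but few live cells belong to blocks, and each block stores a state.*

*(b) For a block storing $\sigma$ there are readings $p,q$ as follows. After stage 2 its members have $\nu=1$. After stage 4 their outputs spell $F(p,\sigma,q)$. After stage 5 their ranks are such that stretching yields a block. The split yields blocks of the same class that store the states $F(p,\sigma,q)$.*

*(c) Suppose the cycle begins in $[s-2U,s]$. If $p\ne\bot$, then at some moment of stage 1 the nearest block or marker on the left is either a block of the same class storing $p$, or the marker, in which case $p=\#$. Conversely, if such a block or the marker is nearest throughout stage 1, then $p$ is its state or $\#$, respectively. The same holds for $q$.*

*(d) If there are no marks, every live cell belongs to a block, and only the first and last members of a block are eroded.*

We first set up the bookkeeping and prove three lemmas.

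### 4.1 Families and clean rounds

A cell can enter the window as a child of a cell on its boundary. Unless it is a mark, it comes from a normal division with no abnormal step in the preceding $U$ steps. There are at most two such divisions per $U$ steps on each side.

Call a cell *spoiled* if it descends from a mark or from such an entrant, or if it takes an abnormal step later in its current cycle. There are few spoiled cells. Lemma 8 will add a few more.

Any $k$ live cells of the window at time $s$ descend from at least $k/4^5-\text{few}$ live cells at each earlier time. So, for an absolute $H$, the ancestors of suitable cells divide both the inner part and the remainder into any prescribed constant number of *layers*. Each layer contains at least $10Q$ live cells at all times, unless a marker intervenes. Letters travel fewer than $3Q$ cells. Each argument below concerns a set of about $Q$ cells and the cells that exchange letters with it, so it is valid after giving up a bounded number of layers. We leave this implicit.

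Fix a class and one of its cycles that begins inside the window. A letter is *genuine* if it was posted by an unspoiled cell or supplied by a marker, and has been handled only by normal steps. In each round, all but few of the letters that a cell receives are genuine.

At the start of the cycle, each unspoiled cell of the class is a *family* by itself. If these cells already form blocks, we take the blocks as families instead. Just before each closing step we merge families between which a genuine local letter has passed. Members that die drop out.

**Lemma 6.** *Addresses increase along a family. At each closing step, and at the step before it, the span of a family contains only members and spoiled cells. Hence erosion removes few members in each round.*

*Proof.* A genuine local letter visits strictly monotone addresses, so it arrives by step $Q+2$. Consider an unspoiled lineage between its sender and its receiver. If the lineage did not carry the letter, it had already died, and it disappears by step $2Q+3$. If it did carry the letter, it has the same class, stays live until the closing step, and joins the family with its address in order. The first two claims follow by induction.

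An eroded member is therefore first, last, or next to a spoiled cell or to the place where one has just vanished. ∎

Let $C$ consist of the surviving members of a family fixed at some moment. Once all unspoiled cells lie in blocks, we also allow $C$ to be two consecutive blocks of the same class, or a marker and the block nearest to it.

A round is *clean* for $C$ if no mark occurs in it and the following holds from step $2$ on. All cells in the span of $C$, other than a marker, are live, have the class of $C$, and read each other truly. Moreover, addresses increase throughout the span of each family in $C$.

**Lemma 7.** *All but few rounds are clean for $C$.*

*Proof.* Let $f$ be the number of spoiled cells that ever lie in the span. Call a member *extreme* if its address is within $f$ of $0$ or of $Q-1$. Call each of the following an *event*: a mark; the birth, death or departure from the span of one of these spoiled cells; the death of an extreme member. There are few events. We show that any round, other than the first two, is clean if there is no event within two rounds of it.

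Dead cells that were present initially or that descend from spoiled cells have disappeared. Members killed at the last closing step disappear at step $1$. So from step $2$ on, the span contains no dead cell and no reading in it may be replaced by $\bot$.

Suppose the span contains a live cell of another class, and take the leftmost cell of that class in it. This cell is not linked to the left. It receives few local letters, since letters of its class cannot cross the ends of the span. It therefore dies at its next closing step, which is an event.

Suppose finally that adjacent cells $u<u'$ in the span of a family have non-increasing addresses. One of them is spoiled, and they are not linked to each other. If $u'$ escapes erosion, it received $Q-1$ local letters from the right. Then the addresses from $u'$ onward are $0,1,2,\dots$, and the first member from $u'$ onward has address at most $f$. Likewise, if $u$ escapes, the last member up to $u$ has address at least $Q-1-f$.

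These two conclusions are incompatible. If just one of $u,u'$ escapes, the other is spoiled or extreme. If neither escapes, a spoiled cell dies. In each case there is an event. ∎

We choose $R$ so large that each half of a stage contains a clean round. In a clean round all members of a family receive the same local letters, including one from each member. Only the first and last members can be eroded in such a round.

### 4.2 Formation of blocks

**Lemma 8.** *Consider the cycles that begin inside the window. After few cells in all are declared spoiled, the unspoiled live cells produced by these cycles form blocks. If there are no marks, no cell of the inner part needs to be declared spoiled.*

*Proof.* **Survival.** Call a family *large* if it contains the survivors of a family that had at least $0.89Q$ members during stage 1. By Lemma 6 a large family has at least $0.88Q$ members until the end of stage 3. So two large families never merge.

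An unspoiled cell sets $\nu=1$ either after receiving $0.9Q$ local letters, or by adopting it from more than $Q/5$ votes. By induction, its family is then large. The families in this induction have more than $Q/6$ members, most of which survive, so they stay within a bounded number of layers.

Let $C_0$ be a large family at the start of stage 2. In a clean round in the first half of the stage, all its members adopt the same value $\beta$ of $\nu$. From then on, no cell of the growing family can adopt the other value, because at most $0.12Q+\text{few}$ votes come from outside $C_0$.

Let $C_1$ be the family containing $C_0$ at the middle of the stage. A clean round for $C_1$ in the second half gives all its members the value $\beta$. Cells that join later have $\nu=0$ when they join. So the whole family dies at the end of stage 3 if $\beta=0$, and $C_0$ survives if $\beta=1$.

After stage 3, all unspoiled cells of the class thus lie in families of at least $0.88Q$ members, and these cannot merge. In a clean round of stage 4, the most frequent value of $\kappa$ has more than $Q/5$ votes. All members adopt it, and they keep it.

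**Stretching.** Number the members at the start of stage 5 as $0,\dots,m-1$. Member $i$ never receives more than $i+\text{few}$ local letters from the left. One of the first few rounds is clean, and in it the member receives at least $i-\text{few}$. Hence $r_L=i\pm\text{few}$ and $\ell=m\pm\text{few}$, and the new addresses of member $i$ are $iQ/m\pm\text{few}$.

Suppose members $i$ and $i+1$ stay adjacent during stages 5 and 6. In each round, the second receives exactly one more local letter from the left than the first, and exactly one fewer from the right. The only exception is a letter still in transit at the end of the round, which requires a mark.

Only few members are lost away from the two ends, since this happens only in unclean rounds. So all but few consecutive pairs have the same $\ell$ and consecutive values of $r$, and their intervals of new addresses abut. The exceptional pairs cut the family into few runs. Declare the children of a few members at each end of each run to be spoiled. The remaining children have increasing addresses. They cover all but $O(R)$ addresses, since only $O(R)$ members were eroded. As the members agree on $\kappa$, the split produces $\kappa$ blocks.

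**The total.** Suppose that during stages 5 and 6 a family has no spoiled cell in its span and receives only genuine local letters. Then its ranks are exact and nothing is discarded. A spoiled cell disturbs only a bounded number of families in this way. A discarded cell can disturb only later cycles of its own class, because no family of another class can form across it. Each class has at most five cycles beginning in the window. So the total number discarded is few, and the bound does not involve $R$. ∎

*Proof of Theorem 5.* We first dispose of frozen steps. After such a step, all live cells descend from the frozen cell or from marks. This forces the window to be the whole word, since otherwise many live cells exist at all times. If the first frozen step occurs by time $s-2U$, we are in the degenerate case. If it occurs later, the argument below, applied up to that moment, shows that the frozen cell is spoiled. It then plays no role.

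For each class, Lemma 8 shows that the first full cycle in the window produces blocks. Consider the next cycle of such a block. A clean round of stage 1 sets $\nu=1$ in all members, so the block survives.

Each slot is held by $Q/w-O(R)$ members, and $Q/w$ is much larger than $R$. A clean round of stage 2 therefore makes the members in each slot agree on the input registers. Few wrong votes cannot change this afterwards.

All but $O(R)$ workers are complete and undisturbed. They have the same input and compute the same output. Wrong outputs give $O(Rw)<Q/5$ votes on $\kappa$ and $O(R)<\theta$ votes in each slot. So a wrong output is never adopted, and a clean round of stage 4 gives every member the right one.

Only $O(R)$ members of a block double in the stretch step. Thus any $Q/2$ consecutive members of a daughter descend from at least $Q/4-O(R)$ members of the parent. The addresses of these parents are consecutive apart from $O(R)$ omissions, so each slot occurs at least $Q/(4w)-O(R)$ times among them. Hence each daughter stores a state.

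Every class has begun its third cycle by time $s-2U$, which gives (a). If the window reaches back to time $0$, the blocks store states from the start.

If a block stores $\sigma$, a wrong bit gets few votes for $x_0$, while the right bit gets more than $\theta$ in a clean round. The argument above then gives (b).

For (c), take a member with address $a$. It has between $a-O(R)$ and $a$ members on its left. A genuine letter with delay in $(a+0.1Q,a+0.9Q)$ therefore comes from the next block on the left, which must have the same class, or from the marker with no block in between. So $x_L$ is always $\bot$ or the correct value, and stage 2 preserves this. Under the converse hypothesis, Lemma 7 gives a round of stage 1 that is clean for the pair. In that round every member receives more than $\theta$ correct votes.

Finally, (d) follows from Lemmas 6 and 8, since the inner part then has no spoiled cells. ∎

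## 5 From one level to the next

We now read a new history from the old one, using only the words at times $0,U,2U,\dots$.

**Definition 8.** A *cluster* is a set of at least $0.9Q$ live cells of one generation and one class, with increasing addresses, whose span has at most $1.5Q$ live cells. At time $gU$, scan the medians of clusters from left to right. Keep each one that is at distance at least $Q/2$ from the last one kept. These cells and the two markers are the *anchors*. They form generation $V'_g$ of the *coarse history*.

The phase of an anchor is the pair formed by its old phase and its age. Bit $j$ of its state is the majority of the ballots with index $j$ within distance $Q/3$. If these bits do not spell a state, the state is $\dagger_0$.

Divide the non-marker cells into intervals called *territories*, one for each non-marker anchor, by cutting halfway between consecutive anchors. A marker's territory is itself, except that the left marker takes all non-marker cells if there is no other anchor. For a cell $u$ at a time in $[gU,(g+1)U)$, let $\mathrm{box}(u)\in V'_g$ be the anchor whose territory contains the ancestor of $u$. The parent of an anchor in $V'_{g+1}$ is the anchor whose territory contains its ancestor at time $gU$.

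Primes will denote quantities of the coarse history.

**Theorem 9.** *There are constants $\eta,\lambda_0,B$ with the following property. If a history starting from $E(y)$ is $\lambda$-noisy and $\lambda\ge\lambda_0$, then its coarse history starts from $y$ and is $\lambda^2$-noisy. For every weight $\omega'$, the function $\omega=\omega'\circ\mathrm{box}$ is a weight, and*
$$\|\omega\|+\langle\omega,X\rangle\le B\big(\|\omega'\|+\langle\omega',X'\rangle\big).$$

Fix $\omega'$ and put $\mu=\langle\omega,c\rangle$. Give each mark the weight of the cell on which it is blamed, so that all marks together weigh at most $7\mu$. Below, $C$ denotes absolute constants, **independent of $t$, $R$ and $Q$**. Constants denoted $A$ may depend on all three.

### 5.1 Anchors and weights

**Lemma 10.** *In the nondegenerate case of Theorem 5, the non-marker anchors in the inner part correspond one-to-one to the blocks. Each has the state stored by its block. The parent of a daughter's anchor is the anchor of the parent block.*

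*Proof.* If the first and last unspoiled cells of a cluster lay in different blocks, they would be at distance at least $1.9Q-O(R)$. So each cluster lies in a single block, apart from few cells. Its median is between $0.44Q$ and $0.56Q$ from either end of that block. Each block is itself a cluster, so exactly one median per block is kept. The majority vote recovers the stored state.

Anchors are at least $0.88Q$ apart, so a territory contains the cells of its block within $0.43Q$ of the anchor. A daughter's anchor has an ancestor at least $0.21Q$ from either end of the parent block. This ancestor is within $0.35Q$ of the parent's anchor. ∎

**Lemma 11.** *Let $u$ be a cell at a time in $[gU,(g+1)U)$. Let $u'$ be a cell at time $(g+1)U$ that lies in or next to the (possibly empty) interval of descendants of $u$. Then $\mathrm{box}(u)\to\mathrm{box}(u')$. Moreover, $\omega$ is a weight.*

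*Proof.* No anchor lies strictly between $u'$ and $\mathrm{box}(u')$. So $\mathrm{box}(u')$ either descends from the territory of $\mathrm{box}(u)$, or is the first anchor on one side of that territory's descendants. This proves the first claim and handles arrows that cross a time $(g+1)U$.

For any other arrow $u\to v$, the territories strictly between $\mathrm{box}(u)$ and $\mathrm{box}(v)$ die out. Their anchors are childless, so $\mathrm{box}(u)\to\mathrm{box}(v)$. ∎

**Lemma 12.** *Let $v$ be live at a time $s\in[gU,(g+1)U]$ and descend from the territory of $b\in V'_g$. Suppose $W(v)$ has more than $k$ marks, where $k\le t$. Then we can charge to $v$ more than $k$ marks, each of weight at least $\omega'(b)/C$. This can be done so that a mark is charged to $v$ only if $s$ is within $6U$ of its time and $v$ is within distance $HQ$ of a place determined by the mark and $s$.*

*Proof.* Let $b_-,b_+\in V'_g$ own the ancestors of the two boundary cells of the window.

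Suppose fewer than $20H$ cells strictly between $b_-$ and $b_+$ have children. From any cell of the window we can apply Lemma 11 at most five times, staying within the window and its boundary, and reach a box between $b_-$ and $b_+$. From there, at most $20H+1$ arrows lead to $b$. A blamed cell is at most two further arrows away. So we charge the marks of $W(v)$.

Otherwise take the $20H$ such cells nearest to $b$. The anchors of their children span at least $(20H-1)Q/2$ live cells at time $(g+1)U$. All of these descend from cells of $W(v)$ at time $s$, of which at most $2HQ$ are live. Normal steps multiply a lineage by at most four. So at least $HQ/4>t$ marks occur among these descendants, in boxes within $20H+1$ arrows of $b$. We charge those marks.

The required place is the position at time $s$ of the mark's descendants in the first case, and of its ancestor in the second. ∎

### 5.2 Two estimates

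**Lemma 13.** $\langle\omega',c'\rangle\le(C/t)\,\mu$.

*Proof.* Call a live cell *tainted* if its window has more than $t$ marks. Let $b\in V'_g$ be abnormal.

**Case 1: $b$ has children.** We claim that every non-marker child is a tainted anchor. Suppose one is not. Theorem 5 applies at time $(g+1)U$, and the case is nondegenerate because a cluster exists. By Lemma 10, $b$ is the anchor of a block storing some $\sigma$. Its children have its phase and spell $F(p,\sigma,q)$. It remains to check that $p$ is permitted when $\sigma$ is live, since $q$ is symmetric.

Suppose $p$ is a live state or $\#$. By Theorem 5(c), at some moment of the cycle of $b$ no block separates it from the source of $p$. A block of generation $g$ lying between them would be present at that moment as itself, as its parent or as a daughter, unless it stores $\dagger_0$. So all coarse cells in between are dead, and $p$ is the true reading.

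Now suppose that the coarse cell adjacent to $b$ on the left is a marker or is live with the same phase, and that no cell lies between their parents. Then no block of generation $g-1$, $g$ or $g+1$ separates the two. The converse in Theorem 5(c) shows that $p$ is true. In every other case $\bot$ is permitted.

Thus $b$ would be normal, which proves the claim. The cost $c'(b)$ is at most three times the number of non-marker children. Anchors are at least $Q/2$ apart, so Lemma 12 charges each mark to at most $C$ of these children. This case contributes at most $C\mu/t$.

**Case 2: $b$ is childless.** Its state is not $\dagger_0$. Choose times $gU=s_0<\dots<s_7=(g+1)U$ with gaps at most $RP$, and let $v_0$ be the anchor $b$.

Suppose $v_j$ is untainted and lies in the middle of the block of $b$ or of its first daughter. Suppose also that the descendants of this block's span suffer at most $t$ marks between times $s_j$ and $s_{j+1}$.

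The values of $\nu$ used at the end of stage 3 are fixed a full stage earlier. So are the outputs and ranks used in the stretch and the split. Any of these that are used before $s_{j+1}$ were therefore fixed by time $s_j$, and are correct by Theorem 5(b). Whatever happens outside the span, erosion removes only few members per round. So at time $s_{j+1}$ the block or its first daughter still has $Q-O(R)$ members. Let $v_{j+1}$ be the middle one. It descends from the territory of $b$.

If this continued up to an untainted $v_7$, then Theorem 5 and Lemma 10 would give $b$ a child. Hence either some $v_j$ is tainted, or more than $t$ marks occur inside the tracked span.

For different $b$, the cells $v_j$ at a given time are at least $Q/2$ apart. So in the first situation Lemma 12 charges each mark at most $C$ times. In the second, the marks come from the territory of $b$ and the two adjacent territories. They have weight at least $\omega'(b)/C$, and each is used at most $C$ times. This case also contributes at most $C\mu/t$. ∎

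**Lemma 14.** $\|\omega\|\le A(\|\omega'\|+\mu)$ *and* $\langle\omega,1_D\rangle\le C\|\omega'\|+A\mu$.

*Proof.* Markers contribute at most $U\|\omega'\|$ to $\|\omega\|$ and are never crowded. Trace each dead cell back to its most recent ancestor that is live or abnormal. This takes at most $Q$ steps, and the ancestor has at least $\rho$ times its weight. Dead cells traced to abnormal cells weigh at most $A\mu$.

A live cell $v$, together with the dead cells traced to it, is of one of three kinds.

*Its window has a mark.* By Lemma 12 with $k=0$, these cells weigh at most $A\mu$ in total.

*Its window has no mark and is degenerate.* Then there are no clusters, and these cells lie in the box of the left marker. They form at most $4^5$ lineages in each coarse step. So they contribute at most $A\|\omega'\|$ to the first sum and $C\|\omega'\|$ to the second.

*It belongs to a block as in Theorem 5(d).* Assign it to the anchor $e$ of this block, or of its parent, at the last multiple of $U$. Then $\mathrm{box}(v)$ is $e$ or is adjacent to $e$. At most $A$ cells are assigned to each $e$. This proves the first bound.

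For the second bound, abnormal crowded cells weigh at most $\mu$. Let $u$ be a normal crowded cell traced to a cell $v$ of the third kind.

If $v$ was eroded, the adjacent member of its block stays live. If $v$ died in a split and was not the last member, the next member has a larger address and so a longer countdown. In either case $u$ can be crowded only if that neighbor's lineage takes an abnormal step first. The first such step has weight at least $\rho^2\omega(u)$ and accounts for at most two cells $u$.

What remains is one crowded cell for each dying block. These weigh at most $C\|\omega'\|$ in total. ∎

*Proof of Theorem 9.* The coarse history starts from $y$ by inspection, and $\omega$ is a weight by Lemma 11. Let $A,C\ge1$ serve in Lemmas 13 and 14. Set
$$t\ge C(8C+8),\qquad\eta=\frac1{16A},\qquad\zeta=\frac\eta A,\qquad\lambda_0=2^{1/\zeta}.$$
The choice of $t$ is not circular, because $C$ is absolute. For a coarse cell $b$ define
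$$Y(b)=\sum_{u:\,\mathrm{box}(u)=b}\big(X(u)-\zeta\big),\qquad X'(b)=\tfrac12\max(Y(b),0).$$

Use the filtration $\mathcal F'_g=\mathcal F_{gU}$. Let $Z\subseteq V'_g$ be $\mathcal F'_g$-measurable. The descendants of its territories are known at each step, and $\lambda^\zeta\ge2$. Applying (1) $U$ times therefore gives
$$\mathbb E\big[\lambda^{\sum_{b\in Z}Y(b)}\mid\mathcal F'_g\big]\le1.$$
Since
$$(\lambda^2)^{\sum_{b\in Z}X'(b)}\le\sum_{Z_1\subseteq Z}\lambda^{\sum_{b\in Z_1}Y(b)},$$
condition (1) holds for the coarse history with parameter $\lambda^2$.

For (2), the definition of $X'$ and Lemma 14 give
$$\langle\omega,X\rangle\le2\langle\omega',X'\rangle+\zeta\|\omega\|\le2\langle\omega',X'\rangle+\eta(\|\omega'\|+\mu).\tag{4}$$
Substitute (4) and the second bound of Lemma 14 into (3). The terms in $\mu$ on the right have total coefficient $2\eta+4\eta A\le1/2$. Hence
$$\mu\le8\langle\omega',X'\rangle+(8C+4)\,\eta\|\omega'\|.\tag{5}$$
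Lemma 13 and the choice of $t$ now yield $\langle\omega',c'\rangle\le\langle\omega',X'\rangle+\eta\|\omega'\|$, which is (2). The last assertion of the theorem follows from (4), (5) and Lemma 14. ∎

## 6 The simulation: Proof of Theorem 1

Set $\lambda=\lambda_0$ and $\varepsilon=\lambda^{-5}$. Choose $j\ge1$ with $n\le N=Q^j\le Qn$. Let $y$ be $E^j(\sigma)$ for a fixed live state $\sigma$, with $x$ written in the first $n$ payload fields. By Lemma 4, $y$ is static. In its noise-free run the payload at time $i$ is therefore $G^i(x)$.

Let $K$ be the least positive integer with
$$\lambda^{2^K/4}\ge2(N+2)(T+1)/\delta.$$
Then $2^K=O(L)$, so $U^K$, $Q^K$ and $B^K$ are all $L^{O(1)}$. Put $\Delta=U^K$ and $\mathsf{Enc}(x)=E^K(y)$. The decoder applies Definition 8 $K$ times to the current word, starting with all phases equal, and outputs the payload. Each application examines windows of constant size, so both maps have the claimed running time.

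By Lemma 2 and Theorem 9, the $K$-th coarse history starts from $y$ and is $\lambda^{2^K}$-noisy. From now on $X$ refers to this history. By (1), each cell has $X\ge1/4$ with conditional probability at most $2\lambda^{-2^K/4}$. Until an abnormal cell appears, the history agrees with the noise-free run from $y$, and each generation has $N+2$ cells. So, with probability at least $1-\delta$, we have $X<1/4$ on all generations up to $T$ or up to the first one containing an abnormal cell, whichever is earlier.

Assume this event. Suppose the first abnormal cells occur in a generation $g\le T$, and let $M$ be the set of them. Let $\omega$ be the least weight equal to $1$ on $M$. It vanishes after generation $g$. There are no crowded cells before generation $g$, and those in generation $g$ are abnormal. So Lemma 3 gives $\|\omega\|\le2|M|$. By (2),
$$|M|\le(1/4+\eta)\cdot2|M|<|M|,$$
a contradiction. The history is thus noise-free through generation $T$, which proves the first claim.

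For the second claim fix $i\le T$. Give generation $g$ the weight $\rho^{i-g}$ for $g\le i$, and weight $0$ for $g>i$. Then $\|\omega\|+\langle\omega,X\rangle\le3(N+2)$. Lift this weight $K$ times by Theorem 9. Every physical cell at a time in $[i\Delta,(i+1)\Delta)$ gets weight $1$. So there are at most $3B^K(N+2)\le nL^c$ such cells, for a suitable $c$. ∎

## 7 Concluding remarks

We have shown that a constant rate of insertions, deletions and substitutions does not prevent reliable computation on a line of identical cells. The alphabet is very large and the threshold very small, and we have not tried to optimize either.

Gács's automaton [Gác01] stores information at a positive rate, whereas ours loses a polylogarithmic factor. It would be interesting to remove this loss. Our bound on the length of the word has the same slack. Keeping the length within a factor $1\pm\alpha$ of its initial value would give population stability in the sense of [GOSS18], on a line and for randomly placed faults.

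Finally, our adversary does not know where future faults will occur, and condition (1) depends on this. We do not know whether the theorem holds against an adversary who knows them in advance.

## References

[AGP06] P. Aliferis, D. Gottesman and J. Preskill. Quantum accuracy threshold for concatenated distance-3 codes. *Quantum Inf. Comput.* 6, 2006.

[ÇG21] I. Çapuni and P. Gács. A reliable Turing machine. arXiv:2112.02152, 2021.

[DRS12] B. Durand, A. Romashchenko and A. Shen. Fixed-point tile sets and their applications. *J. Comput. Syst. Sci.* 78, 2012.

[Gác86] P. Gács. Reliable computation with cellular automata. *J. Comput. Syst. Sci.* 32, 1986.

[Gác01] P. Gács. Reliable cellular automata with self-organization. *J. Stat. Phys.* 103, 2001.

[GOSS18] S. Goldwasser, R. Ostrovsky, A. Scafuro and A. Sealfon. Population stability: regulating size in the presence of an adversary. *PODC*, 2018.

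[GR88] P. Gács and J. Reif. A simple three-dimensional real-time reliable cellular array. *J. Comput. Syst. Sci.* 36, 1988.

[HS17] B. Haeupler and A. Shahrasbi. Synchronization strings: codes for insertions and deletions approaching the Singleton bound. *STOC*, 2017.

[Kur78] G. L. Kurdyumov. An example of a nonergodic homogeneous one-dimensional random medium with positive transition probabilities. *Soviet Math. Dokl.* 19, 1978.

[Lin68] A. Lindenmayer. Mathematical models for cellular interactions in development I, II. *J. Theor. Biol.* 18, 1968.

[RT10] A. D. Ramos and A. Toom. Nonergodicity and growth are compatible for 1D local interaction. *Braz. J. Probab. Stat.* 24, 2010.

[SZ99] L. J. Schulman and D. Zuckerman. Asymptotically good codes correcting insertions, deletions, and transpositions. *IEEE Trans. Inf. Theory* 45, 1999.

[Too04] A. Toom. Non-ergodicity in a 1-D particle process with variable length. *J. Stat. Phys.* 115, 2004.

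[Tsi78] B. S. Tsirelson. Reliable storage of information in a system of locally interacting unreliable elements. *Lecture Notes in Math.* 653, 1978.

[vN56] J. von Neumann. Probabilistic logics and the synthesis of reliable organisms from unreliable components. In *Automata Studies*, 1956.
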